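\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{thmIntro}{Theorem}
\newtheorem{corIntro}[thmIntro]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newtheorem{remark}[prop]{Remark}
\newtheorem{question}[prop]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Log}{Log}

\title[Superrigidity of almost isometric embeddings]{Superrigidity of almost isometric embeddings of symmetric spaces and affine buildings}
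\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a symmetric space of non-compact type or a $p$-adic Bruhat--Tits building, without factors of rank one. Let $X'$ be a space of the same kind, of arbitrary rank. We prove that a quasi-isometric embedding $X\to X'$ whose multiplicative constant is close to $1$ comes from a homomorphism of algebraic groups: up to a bounded error, it is an isometric embedding together with a slow drift along the centralizer. The threshold does not depend on the additive constant. This extends a theorem of Fisher and Whyte from equal to arbitrary rank. As an application, every injective morphism between such buildings is equivariant for an algebraic homomorphism.
\end{abstract}

\maketitle

\section{Introduction}

Homomorphisms of semisimple groups over local fields induce maps of the associated symmetric spaces \cite{Mos} and Bruhat--Tits buildings \cite{Lan}. Appenzeller, Flamm and Jaeck \cite{AFJ} recently introduced morphisms of generalized affine buildings whose source and target may have different root systems, and they constructed such morphisms from group homomorphisms. Their framework includes the asymptotic cones of symmetric spaces. This raises the inverse problem: how much geometry must a map preserve for a homomorphism to lie behind it?

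At large scale, this is the problem of finding a quasi-isometric analogue of Margulis superrigidity. Quasi-isometries of irreducible spaces of higher rank are rigid by Kleiner--Leeb \cite{KL1} and Eskin--Farb \cite{EF}. Fisher and Whyte \cite{FW} showed that quasi-isometric embeddings need not be. They also showed that rigidity returns for irreducible spaces of \emph{equal} rank when the multiplicative constant is close to $1$. They left open whether any rigidity survives when the rank increases.

In this article we prove that it does, for every target.

\subsection{Almost isometric embeddings come from homomorphisms}
Let $K$ be $\R$ or $\Q_p$. Finite extensions of these fields are covered by restriction of scalars. Let $G$ be a simply connected semisimple $K$-group whose almost simple factors all have $K$-rank at least $2$, and let $G'$ be any adjoint semisimple $K$-group. Denote by $(X,d)$ and $(X',d')$ their symmetric spaces or Bruhat--Tits buildings, with base points $o$ and $o'$. The invariant metrics are fixed, with an arbitrary scale on each irreducible factor. A map $f$ is an \emph{$(L,C)$-quasi-isometric embedding} if
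\[
L^{-1}d(x,y)-C\le d'(f(x),f(y))\le L\,d(x,y)+C\qquad\text{for all }x,y.
\]

\begin{thmIntro}\label{thm:main}
For every $\eta>0$ there is $\varepsilon=\varepsilon(X,X',\eta)>0$ with the following property. Let $f\colon X\to X'$ be a $(1+\varepsilon,C)$-quasi-isometric embedding, with $C$ arbitrary. Then there are a $K$-homomorphism $\rho\colon G\to G'$ with finite kernel, a map $h\colon G(K)\to Z(K)$ to the centralizer $Z$ of $\rho(G)$, and a constant $C'$, such that for all $g,g_1,g_2\in G(K)$:
\begin{enumerate}[label=(\arabic*)]
\item $d'\big(f(go),\rho(g)h(g)o'\big)\le C'$;
\item $\big|d'(\rho(g_1)o',\rho(g_2)o')-d(g_1o,g_2o)\big|\le C'$;
\item $d'(h(g_1)o',h(g_2)o')\le \eta\, d(g_1o,g_2o)+C'$.
\end{enumerate}
\end{thmIntro}

By (2) and \cite{Mos,Lan}, the homomorphism $\rho$ induces an equivariant isometric embedding $\iota\colon X\to X'$. The theorem says that $f$ stays close to the graph of a slowly varying map from $\iota(X)$ to the directions parallel to $\iota(X)$. Conversely, for small $\eta$ the conditions (1)--(3) make $f$ a quasi-isometric embedding with multiplicative constant $1+O(\eta)$.

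\begin{remark}
None of the restrictions in the statement can be dropped.
\begin{enumerate}[label=(\alph*)]
\item Small distortion is needed. For $r\ge2$ the symmetric space of $\mathrm{SL}_{r+1}(\R)$ embeds quasi-isometrically in that of $\mathrm{Sp}_{2r}(\R)$ \cite{FW}, although no non-trivial homomorphism exists.
\item Higher rank is needed. After rescaling, the complex hyperbolic plane admits a $(1,C)$-quasi-isometric embedding in a real hyperbolic space \cite{BS}.
\item The map $h$ is needed. The symmetric space of $\mathrm{SL}_{n+1}(\R)$ contains the product of that of $\mathrm{SL}_n(\R)$ with a line, and hence the graph of any Lipschitz function.
\end{enumerate}
\end{remark}

\subsection{Applications and examples}
The first consequence is immediate.

\begin{corIntro}
There is $\varepsilon>0$ such that $X$ admits a $(1+\varepsilon,C)$-quasi-isometric embedding $f$ in $X'$, for some $C$, if and only if it admits an isometric embedding induced by a homomorphism. If the centralizer of the homomorphism attached to $f$ is compact, then $f$ is at bounded distance from an isometric embedding.
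\end{corIntro}

\begin{example}
Let $X=\mathrm{SL}_3(\R)/\mathrm{SO}_3$ and $X'=\mathrm{SL}_6(\R)/\mathrm{SO}_6$, of ranks $2$ and $5$. Scale the metrics so that the symmetric square induces an isometric embedding. The only six-dimensional representations satisfying (2) are the symmetric square and its dual, and both are absolutely irreducible. Thus every $(1+\varepsilon,C)$-quasi-isometric embedding $X\to X'$ is at bounded distance from an isometric one.
\end{example}

The second consequence is a converse, in higher rank, to the construction of morphisms from homomorphisms in \cite{Lan,AFJ}. For $K=\R$ its first assertion is classical.

\begin{thmIntro}\label{thm:morphisms}
Every isometric embedding $X\to X'$ is equivariant for a $K$-homomorphism $G\to G'$ with finite kernel. For $K=\Q_p$, the same holds for the map $X\to X'$ underlying any injective morphism of affine $\R$-buildings in the sense of \cite{AFJ}.
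\end{thmIntro}

\subsection{Relation to earlier work}
The closest result is the corollary on embeddings with small constants in \cite[\S1]{FW}. Further rigidity theorems in equal rank appear in \cite{Ngu} and \cite[Appendix A]{BBP}. The arguments in equal rank rely on the structure of quasiflats of top dimension, which is not available when the rank increases. A measurable relative of Theorem~\ref{thm:main} is the local rigidity of cocycles of Fisher and Margulis \cite{FM}. There an invariant probability measure is given, whereas here there is none.

We replace quasiflats by gradings of the Lie algebra $V$ of $G'$. Each flat of $X$ is shown to determine a grading of $V$, and the way these gradings fit together forces them to come from a representation of $G$. Several ingredients have well-known ancestors. Asymptotic cones were used for quasi-isometric rigidity in \cite{KL1}, and their description over valued fields is taken from \cite{KT}. For subbuildings of top dimension, root groups were extended to the ambient building in \cite{KL2}. Our passage from local to global gradings is a version for flats of the cone criterion for dominated splittings, see \cite{BPS} and the local-to-global principle of \cite{KLP}. The telescoping argument of Section~\ref{sec:limits} is of Hyers--Ulam type.

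The constant $\varepsilon$ comes from a compactness argument and is not effective. The proof uses characteristic zero in an essential way.

\begin{question}
Does Theorem~\ref{thm:main} hold over $\mathbb{F}_q(\!(t)\!)$, if one allows Frobenius twists and derivations? Does it hold for non-uniform lattices in place of $X$?
\end{question}

\subsection{Structure of the paper}
Section~\ref{sec:norms} recalls spaces of norms and their ultralimits. In Section~\ref{sec:gradings} we introduce systems of gradings and show that root elements act on them. Section~\ref{sec:limits} treats the limiting case $\varepsilon\to0$ and deduces that an almost isometric embedding is locally graded. Section~\ref{sec:global} makes these gradings global. Theorems~\ref{thm:main} and~\ref{thm:morphisms} are proved in Section~\ref{sec:proofs}.

\section{Buildings of norms}\label{sec:norms}
This section fixes notation and describes flats in the asymptotic cone of $X'$.

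\subsection{Notation}
Put $\pi=2$ if $K=\R$ and $\pi=1/p$ if $K=\Q_p$. Thus $\pi\in\Q$ and $|\pi|>1$. Logarithms of real numbers are taken to the base $|\pi|$. We write $\Log$ for the logarithm of a unipotent operator. In a fixed dimension it is a polynomial with rational coefficients.

Let $S$ be a maximal $K$-split torus of $G$, let $Y$ be its cocharacter lattice, and put $\fa=Y\otimes\R$. Let $\Sigma\subset\fa^*$ be the relative root system and $W$ its Weyl group. For $v\in Y$ put $a^v=v(\pi)$. There is a $W$-invariant Euclidean norm on $\fa$ with $d(o,a^vo)=|v|+O(1)$, and $\fa^*$ carries the dual norm. Let $\fg_\gamma\subset\fg$ be the root spaces, and let $U_\gamma$ be the unipotent group with Lie algebra $\fg_\gamma\oplus\fg_{2\gamma}$. Besides the Bruhat decomposition we use the following standard facts, see \cite{BT} and \cite[\S7.2]{PR}.
\begin{enumerate}[label=(F\arabic*)]
\item There is a compact set $D$ with $G(K)=D\{a^v:v\in Y\}D$. The group $G(K)$ is generated by the $U_\gamma(K)$.
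\item Every non-zero $E\in\fg_\gamma$ lies in an $\mathfrak{sl}_2$-triple $(E,\gamma^\vee,E_-)$ with $E_-\in\fg_{-\gamma}$. The element $\exp(E)\exp(-E_-)\exp(E)$ normalizes $S$ and induces the reflection $s_\gamma$. By the representation theory of $\mathfrak{sl}_2$, we have $\fg_\beta=[E,\fg_{\beta-\gamma}]$ for every root $\beta\ne\gamma$ with $\beta(\gamma^\vee)>0$.
\end{enumerate}
We write $V$ for the Lie algebra of $G'$, so that $G'\subset\operatorname{Aut}(V)$. The same letter is used after extension of scalars.

\subsection{Spaces of norms}
Over $\R$ we consider Euclidean norms. Over a complete non-Archimedean field we consider norms with an orthogonal basis, that is, a basis with $\|\sum x_ie_i\|=\max|x_i|\|e_i\|$. Any two such norms $\nu,\nu'$ have a common orthogonal basis. The multiset of numbers $\log(\nu(e_i)/\nu'(e_i))$ does not depend on that basis, and its Euclidean length is a CAT(0) metric. The geodesic from $\nu$ to $\nu'$ keeps the basis orthogonal and interpolates the numbers $\log\nu(e_i)$ linearly. See \cite[II.10]{BH} and \cite[\S3]{Par}.

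Fix a norm $\|\cdot\|$ on $V$ for which the simple ideals $V_i$ are orthogonal. Attach to $g\in G'(K)$ the norm $x\mapsto\|g^{-1}x\|$. This gives a point of the product of the spaces of norms on the $V_i$. Rescale the factors of this product by positive constants, which does not change its geodesics. By the Cartan decomposition, the constants can be chosen so that the resulting pseudo-metric on $G'(K)$ differs from $d'(go',ho')$ by a bounded amount. We denote it by $d'(g,h)$. There is a constant $B_0$ with
\begin{equation}\label{eq:sup}
B_0^{-1}d'(g,h)\le\sup_{x\ne0}\big|\log\|g^{-1}x\|-\log\|h^{-1}x\|\big|\le B_0\,d'(g,h).
\end{equation}
We define $d$ on $G(K)$ in the same way, using the adjoint representation.

The orbits of $o$ and $o'$ are coarsely dense. After changing the additive constant, we may therefore regard a quasi-isometric embedding $X\to X'$ as a map $f\colon G(K)\to G'(K)$. Given such a map, we write
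\[
\|x\|_g=\|f(g)^{-1}x\|\qquad(g\in G(K),\ x\in V).
\]

\subsection{Ultralimits}\label{sub:ultra}
Let $\omega$ be a non-principal ultrafilter on $\mathbb{N}$ and let $k_j\to\infty$ be integers. For $x=(x_j)$ in the ultrapower ${}^*K$ define $|x|\in[0,\infty]$ by
\[
\log|x|=\lim_\omega k_j^{-1}\log|x_j|.
\]
Then $R=\{|x|<\infty\}$ is a Henselian valuation ring with maximal ideal $\{|x|=0\}$. Its residue field $F$ contains $K$ and carries a non-Archimedean absolute value that is trivial on $K$. The field $F$ is complete, since it is an ultralimit of metric spaces \cite[I.5.53]{BH}. Let $\varpi\in F$ be the class of $(\pi^{k_j})$, so that $\log|\varpi|=1$.

As $R$ is Henselian of residue characteristic zero, $R\to F$ has a section over $K$. Hence $G(R)\to G(F)$ is surjective and $K$ is existentially closed in $F$. In particular $S$ remains a maximal split torus over $F$. In $G(F)$ we put $a^v=v(\varpi)$, which is the class of $(a^{k_jv})$.

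The pseudo-metrics $d$ and $d'$ make sense over $F$. Suppose that $g_j,h_j\in G'(K)$ are at distance $O(k_j)$ from $1$. They define elements $g,h\in G'(F)$. Take common orthogonal bases for the norms attached to $g_j$ and $h_j$, normalized to have length about $1$ for the first norm. These bases converge to a common orthogonal basis for the norms attached to $g$ and $h$. Consequently
\[
d'(g,h)=\lim_\omega k_j^{-1}d'(g_j,h_j).
\]
The same formula holds for $d$ on $G(R)$. For $K=\R$ the field $F$ is real closed, and the metric quotient of $G(F)$ is the asymptotic cone of $X$. It is one of the symmetric buildings studied in \cite{KT,App,AFJ}.

\subsection{Flats and gradings}

\begin{lemma}\label{lem:flat}
Let $(g_v)_{v\in Y}$ be elements of $G'(F)$ with $d'(g_v,g_w)=|v-w|$, and let $\nu_v$ be the attached norms. There is a decomposition $V=\bigoplus_{\chi\in\fa^*}V_\chi$, with projectors $p_\chi$, such that
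\[
\log\nu_v(x)=\max_\chi\big(\log\nu_0(p_\chi x)-\chi(v)\big)\qquad(v\in Y,\ x\in V).
\]
Suppose moreover that $e\in Y$ is such that the numbers $\chi(e)$ with $V_\chi\ne0$ differ pairwise by at least $1$. Take any common orthogonal basis of $\nu_{me}$ and $\nu_{-me}$, and group its vectors according to the ratio of the two norms. The resulting projectors have $\nu_0$-norm at most $1$ and are within $|\pi|^{-m}$ of the $p_\chi$.
\end{lemma}

\begin{proof}
Fix $e\in Y$. For $|t|\le m$ the norm $\nu_{te}$ lies on the geodesic from $\nu_{-me}$ to $\nu_{me}$. A common orthogonal basis of the endpoints therefore gives projectors $q_s$, indexed by $s\in\R$, with
\[
\log\nu_{te}(x)=\max_s\big(\log\nu_0(q_sx)-st\big)\qquad(|t|\le m).
\]
The set of $s$ that occur is determined by $\nu_0$ and $\nu_e$. Let $\sigma$ be its smallest gap.

Let $q'_s$ be a second such family, valid on an interval at least as long. Evaluating at $t=\pm m$ shows that $q_sq'_{s'}$ and $q'_{s'}q_s$ have $\nu_0$-norm at most $|\pi|^{-m|s-s'|}$. Since
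\[
q'_s-q_s=q'_s(1-q_s)-(1-q'_s)q_s,
\]
this difference has norm at most $|\pi|^{-m\sigma}$. By completeness the projectors converge as $m\to\infty$, and the formula holds on the whole line. The same estimate will give the last assertion of the lemma.

Apply this to all lines $w+\Z e$. The summand of index $s$ is
\[
\{x:\log\nu_{w+te}(x)\le-st+O(1)\text{ for }t\in\Z\}.
\]
It does not depend on $w$, because parallel lines stay at bounded distance. So the projectors attached to $e$ have norm at most $1$ for every $\nu_w$. They therefore preserve the summands attached to any other vector $e'$. The decompositions attached to a basis of $Y$ thus commute, and their common refinement is the required one.
\end{proof}

\section{Systems of gradings}\label{sec:gradings}
Here we show that a compatible choice of gradings of $V$, one for each apartment, is equivariant under the root groups. Throughout this section $(k,\varpi)$ is either $(K,\pi)$ or a pair $(F,\varpi)$ as in \S\ref{sub:ultra}, and $a^v=v(\varpi)$.

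\subsection{The action of root elements}
A \emph{grading} is a decomposition $V=\bigoplus_{\chi\in\fa^*}V_\chi$ with $[V_\chi,V_\psi]\subset V_{\chi+\psi}$. For $A\subset\fa^*$ we write $V_A=\bigoplus_{\chi\in A}V_\chi$.

\begin{defn}
A \emph{system of gradings} is a family $(V^g)_{g\in G(k)}$ of gradings such that for all $g$ and $\chi$:
\begin{enumerate}[label=(S\arabic*)]
\item $V^{gu}_{\chi+\R_{\ge0}\gamma}=V^g_{\chi+\R_{\ge0}\gamma}$ for $\gamma\in\Sigma$ and $u\in U_\gamma(k)$;
\item $V^{gn}_\chi=V^g_{n\chi}$ for $n\in G(k)$ normalizing $S$.
\end{enumerate}
We denote the projectors by $p^g_\chi$ and abbreviate $V_\chi=V^1_\chi$. The algebra $\fd$ of derivations of $V$ is graded by means of $V^1$.
\end{defn}

For example, a homomorphism $\rho$ with weight spaces $V_\chi$ gives the system $V^g_\chi=\rho(g)V_\chi$.

\begin{prop}\label{prop:action}
Let $(V^g)$ be a system of gradings. For $u\in U_\gamma(k)$ and $E\in\fg_\gamma(k)$ put
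\[
c(u)=\sum_\chi p^u_\chi p^1_\chi,\qquad\theta(E)=\Log c(\exp E).
\]
\begin{enumerate}[label=(\alph*)]
\item The operator $c(u)$ is a unipotent automorphism of $V$, and $\Log c(u)\in\bigoplus_{\kappa>0}\fd_{\kappa\gamma}$.
\item We have $c(u)V^g_\chi=V^{ug}_\chi$ for all $g\in G(k)$ and all $\chi$.
\item The map $\theta$ is $\Q$-linear on each root space. If $E\in\fg_\gamma(k)$ and $E'\in\fg_\beta(k)$ with $\beta\notin\R_{<0}\gamma$, then $[\theta(E),\theta(E')]=\theta([E,E'])$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a positive system. Let $\Delta$ be its basis, $N$ its unipotent group, and $\cC\subset\fa^*$ the closed cone spanned by $\Delta$. Put $\cC'=\cC\setminus\{0\}$. Let $\cU$ be the group of automorphisms $\phi$ of $V$ with $(\phi-1)V_\chi\subset V_{\chi+\cC'}$ for all $\chi$. For $\gamma>0$ define $\cU_\gamma\subset\cU$ in the same way, with $\R_{>0}\gamma$ in place of $\cC'$.

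By (S1), the spaces $V^n_{\chi+\cC}$ and $V^n_{\chi+\cC'}$ do not depend on $n\in N(k)$. Both $V_\chi$ and $V^n_\chi$ map isomorphically onto their quotient. Hence $\Phi(n)=\sum_\chi p^n_\chi p^1_\chi$ is a Lie algebra automorphism, and it is the unique element of $\cU$ that carries $V^1$ to $V^n$. By (S1) again,
\begin{equation}\label{eq:step}
\Phi(n)^{-1}\Phi(nu)\in\cU_\gamma\qquad(\gamma>0,\ u\in U_\gamma(k)).
\end{equation}
Taking $n=1$ proves (a).

Let $\alpha\in\Delta$. The ray through $\alpha$ is extremal in $\cC$. So there are homomorphic retractions $r_\alpha\colon N\to U_\alpha$ and $r'_\alpha\colon\cU\to\cU_\alpha$ that kill the subgroups attached to the other rays. Any $n\in N(k)$ is the product of $r_\alpha(n)$ with root elements from those other rays. Thus \eqref{eq:step} gives $r'_\alpha\Phi(n)=\Phi(r_\alpha n)$. Applying $r'_\alpha$ to \eqref{eq:step}, we find
\begin{equation}\label{eq:simple}
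\Phi(n)^{-1}\Phi(nu')=\Phi(r_\alpha n)^{-1}\Phi\big((r_\alpha n)u'\big)\qquad(u'\in U_\alpha(k)).
\end{equation}

To prove (b), let $u\in U_\gamma(k)$, and choose the positive system so that $\gamma$ is dominant. As $\Sigma$ has no component of rank one, $\gamma$ is not proportional to a simple root. Hence $r_\alpha(un)=r_\alpha(n)$ for all $\alpha\in\Delta$. By \eqref{eq:simple}, the map $n\mapsto\Phi(un)\Phi(n)^{-1}$ is invariant under right multiplication by the groups $U_\alpha(k)$, $\alpha\in\Delta$. By (F2) these groups surject onto the abelianization of the nilpotent group $N(k)$, so they generate it. The map is therefore constant, that is, $\Phi(un)=c(u)\Phi(n)$.

Thus the two systems $g\mapsto c(u)V^g$ and $g\mapsto V^{ug}$ agree on $N(k)$. It remains to see that a system is determined by its values on $N(k)$. Write $g=n\dot wb$ by the Bruhat decomposition, with $n\in N(k)$, $w\in W$, and $b$ in the minimal parabolic subgroup. Then (S1) and (S2) give
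\[
V^g_{\chi+\cC}=V^n_{w(\chi+\cC)}.
\]
If $w_0$ is the longest element, then $V^g_{\chi-\cC}=V^{g\dot w_0}_{w_0\chi+\cC}$ is determined as well. The intersection of these two spaces is $V^g_\chi$. This proves (b).

Now take any positive system. For a root element $u\in N(k)$, part (b) and the uniqueness of $\Phi$ give $\Phi(un)=c(u)\Phi(n)$. So $\Phi$ is a homomorphism. By the Malcev correspondence, $\Log\circ\Phi\circ\exp$ is a homomorphism of Lie algebras over $\Q$. Two roots as in (c) lie in a common positive system, and (c) follows.
\end{proof}

The relations in (c) form a presentation of $\fg$. This is familiar from the theory of root graded Lie algebras \cite{BM}. We include a proof that covers non-reduced root systems.

\begin{lemma}\label{lem:presentation}
Let $\tilde\fg$ be the Lie algebra over $K$ generated by the vector spaces $\fg_\gamma$, subject to the bracket relations of $\fg$ between $\fg_\gamma$ and $\fg_\beta$ for $\beta\notin\R_{<0}\gamma$. Then $\tilde\fg\to\fg$ is an isomorphism.
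\end{lemma}

\begin{proof}
The map is surjective because $G$ has no anisotropic factor. The algebra $\tilde\fg$ is graded by the root lattice. Every root has positive scalar product with some root not proportional to it. By (F2), each root space is therefore spanned by brackets of root vectors with linearly independent degrees. In particular $\tilde\fg$ is perfect.

Let $\ell\subset\fa^*$ be a line. Let $x\in\tilde\fg$ be an iterated bracket of root vectors with degrees in $\ell$, and let $\mu$ be its degree. We claim that $[x,\fg_\beta]\subset\fg_{\beta+\mu}$ whenever $\beta+\mu\ne0$. For $\beta\notin\ell$ this follows from the relations by induction. For $\beta\in\ell$ it suffices to consider $[x,[E',E'']]$, where $E'$ and $E''$ have degrees outside $\ell$. The Jacobi identity turns this into brackets of two root vectors whose degrees lie outside $\ell$ and have non-zero sum in $\ell$. Such degrees are linearly independent, so the relations apply.

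By the claim, $\tilde\fg$ is spanned by the $\fg_\beta$ and the $[\fg_\beta,\fg_{-\beta}]$. So it is finite-dimensional, and the kernel of $\tilde\fg\to\fg$ lies in degree $0$. The kernel is an ideal, hence central. A perfect finite-dimensional central extension of a semisimple Lie algebra is trivial, by Levi's theorem.
\end{proof}

\subsection{Graded maps}
We now describe the maps that give rise to systems of gradings.

\begin{defn}
Let $\Omega\subset\fa^*$ and $\delta\ge0$. A coarsely Lipschitz map $f\colon G(k)\to G'(k)$ is \emph{$(\Omega,\delta)$-graded} if there is a constant $M$ with the following property. For each $g\in G(k)$ there is a decomposition $V=\bigoplus_{\chi\in\Omega}V^g_\chi$, with projectors $p^g_\chi$, such that for all $v\in Y$:
\begin{enumerate}[label=(G\arabic*)]
\item $\|p^g_\chi x\|_{ga^v}\le M\|x\|_{ga^v}$ for all $x\in V$;
\item $\big|\log\|x\|_{ga^v}-\log\|x\|_g+\chi(v)\big|\le\delta|v|+M$ for all non-zero $x\in V^g_\chi$.
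\end{enumerate}
We call $(\Omega,\delta)$ \emph{admissible} in either of two cases. The first is $(\Omega,\delta)=(\fa^*,0)$. In the second, $\Omega$ is finite and $W$-invariant, and $3\delta$ is smaller than
\begin{itemize}
\item the distance between distinct points of $\Omega\cup(\Omega+\Omega)\cup(\Omega-\Omega)\cup\Sigma$, and
\item the distance from any point of $\Omega-\Omega$ to any ray $\R_{\ge0}\gamma$, $\gamma\in\Sigma$, not containing it.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:system}
Let $f$ be $(\Omega,\delta)$-graded, with $(\Omega,\delta)$ admissible. Then $(V^g)$ is a system of gradings. For fixed $\Omega$, it depends only on $f$.
\end{lemma}

\begin{proof}
Let $H$ be $\fa$ or a half-space $\{\gamma\ge0\}$. Its dual cone $H^*$ is $\{0\}$ or $\R_{\ge0}\gamma$ respectively. Suppose that
\[
\log\|x\|_{ga^v}\le-\mu(v)+\delta'|v|+O(1)\qquad(v\in Y\cap H),
\]
and that $p^g_\chi x\ne0$. By (G1) and (G2) we get $(\chi-\mu)(v)\ge-(\delta+\delta')|v|$ on $H$. Hence $\chi-\mu$ is within $\delta+\delta'$ of $H^*$.

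All assertions follow from this observation and admissibility. Uniqueness is the case $H=\fa$. For the compatibility with brackets, use $\|[x,y]\|_g\le M_0\|x\|_g\|y\|_g$, where $M_0$ depends only on $\|\cdot\|$, and take $\delta'=2\delta$. For (S1), note that $d(ga^v,gua^v)=d(1,a^{-v}ua^v)$ is bounded on $\{\gamma(v)\ge0\}$. For (S2), note that $gna^v=ga^{nv}n$ stays at bounded distance from $ga^{nv}$.
\end{proof}

Proposition~\ref{prop:action}(a) leaves the real numbers $\kappa$ undetermined. The next lemma gives a criterion for $\kappa=1$.

\begin{lemma}\label{lem:weights}
In the situation of Lemma~\ref{lem:system}, assume that $\theta(\varpi^iE)=\varpi^i\theta(E)$ for all $\gamma\in\Sigma$, $E\in\fg_\gamma(K)$ and $i\in\Z$. Then $\theta(\fg_\gamma(K))\subset\fd_\gamma$. Moreover $\chi(\gamma^\vee)\in\Z$ for all $\gamma\in\Sigma$ and all $\chi$ with $V_\chi\ne0$.
\end{lemma}

\begin{proof}
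Let $v\in Y$ and $i=\gamma(v)$. We have $a^v\exp(E)=\exp(\varpi^iE)a^v$, so (S2) gives
\[
c(\exp\varpi^iE)=\sum_\chi p_\chi^{a^v\exp E}\,p_\chi^{a^v}.
\]
The points $a^v\exp E$ and $a^v$ are at constant distance. By (G1), this operator is bounded for $\|\cdot\|_{a^v}$, uniformly in $v$. The same is then true of its logarithm $\varpi^{\gamma(v)}\theta(E)$.

Suppose that $x\in V_\chi$ and that $\theta(E)x$ has a non-zero component in $V_{\chi+\kappa\gamma}$. Then (G1) and (G2) give
\[
(1-\kappa)\gamma(v)\le2\delta|v|+O(1)\qquad(v\in Y).
\]
Hence $|\gamma-\kappa\gamma|\le2\delta$, and $\kappa=1$ by admissibility.

Now take $E\ne0$ and $E_-$ as in (F2). By what we have just shown, the automorphism $c(\exp E)c(\exp(-E_-))c(\exp E)$ maps $V_\chi$ into $V_{\chi+\Z\gamma}$. By Proposition~\ref{prop:action}(b) and (S2), it maps $V_\chi$ onto $V_{s_\gamma\chi}$. Thus $\chi(\gamma^\vee)\in\Z$.
\end{proof}

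\section{Limits of almost isometric embeddings}\label{sec:limits}
A sequence of embeddings whose multiplicative constants tend to $1$ converges to an isometric embedding of buildings over $F$. In this section we prove that the weights of such a limit lie in the finite $W$-invariant set
\[
\Omega=\{\chi\in\fa^*:\ |\chi|\le B_0\text{ and }\chi(\gamma^\vee)\in\Z\text{ for all }\gamma\in\Sigma\}.
\]
From now on $\Omega$ denotes this set.

\begin{remark}
No such integrality holds for general morphisms of symmetric buildings. For $r\in\Q_{>0}$, the substitution $t\mapsto t^r$ on real Puiseux series induces a morphism \cite{AFJ} that multiplies all distances by $r$. We must therefore use that our map is a limit.
\end{remark}

Let $f_j\colon G(K)\to G'(K)$ be $(1+1/j,C_j)$-quasi-isometric embeddings with $f_j(1)=1$, and let $k_j\ge j(C_j+1)$ be integers. Form $F$ as in \S\ref{sub:ultra}. For $g\in G(F)$ choose a lift $(g_j)\in G(R)$, and let $f_\omega(g)$ be the class of $(f_j(g_j))$. The map $f_\omega\colon G(F)\to G'(F)$ preserves distances, and the norm $\|\cdot\|_g$ does not depend on the lift. By Lemma~\ref{lem:flat}, $f_\omega$ is $(\fa^*,0)$-graded. So it defines a system of gradings $(V^g)$ and a map $\theta$.

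\begin{prop}\label{prop:integral}
Every $\chi$ with $V^1_\chi\ne0$ belongs to $\Omega$.
\end{prop}

\begin{proof}
The bound $|\chi|\le B_0$ follows from \eqref{eq:sup}. By Lemma~\ref{lem:weights}, it suffices to prove that $\theta(\varpi^iE)=\varpi^i\theta(E)$ for fixed $E\in\fg_\gamma(K)$ and $i\in\Z$. Since $\pi$ is rational, we know that
\begin{equation}\label{eq:pi}
\theta(\pi tE)=\pi\,\theta(tE)\qquad(t\in F).
\end{equation}
The idea is to iterate this identity $|i|k_j$ times before passing to the limit.

Choose $e\in Y$ such that the numbers $\chi(e)$ with $V_\chi\ne0$ differ pairwise by at least $1$. Let $m$ be a positive integer. For each $j$ and each $g\in G(K)$, choose a common orthogonal basis for the norms attached to $f_j(ga^{mk_je})$ and $f_j(ga^{-mk_je})$. Order it by the ratio of the first norm to the second. Cut it into blocks of sizes $\dim V_\chi$, in the order of the numbers $-\chi(e)$, and let $q_{j,\chi}(g)$ be the resulting projectors. Viewing $\Log$ as a polynomial, put
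\[
\theta_j(l)=\Log\Big(\sum_\chi q_{j,\chi}(\exp\pi^lE)\,q_{j,\chi}(1)\Big)\qquad(l\in\Z).
\]

Let $(l_j)$ be any sequence of integers with $|l_j|\le|i|k_j+1$. Let $t\in F$ be the class of $(\pi^{l_j})$, and put $g=\exp(tE)$. By Proposition~\ref{prop:action}, the grading $V^g$ has the same weights and multiplicities as $V^1$. By Lemma~\ref{lem:flat}, the class of $(q_{j,\chi}(\exp\pi^{l_j}E))$ is within $|\pi|^{-m}$ of $p^g_\chi$ for the norm $\|\cdot\|_g$, and both operators have norm at most $1$. The same holds at the point $1$. The distance $d(1,g)$ is bounded in terms of $i$. Hence there is a constant $B$, independent of $m$ and of $(l_j)$, such that
\begin{equation}\label{eq:approx}
\log\big\|[\theta_j(l_j)]-\theta(tE)\big\|\le B-m.
\end{equation}
Here brackets denote the class over $F$, and we use the operator norm of $\|\cdot\|$.

For each $j$, let $l_j$ maximize $\|\theta_j(l+1)-\pi\theta_j(l)\|$ over $|l|\le|i|k_j$. Apply \eqref{eq:approx} to $(l_j)$ and $(l_j+1)$, and use \eqref{eq:pi}. For $\omega$-almost all $j$ we obtain
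\[
\log\|\theta_j(l+1)-\pi\theta_j(l)\|\le(B+1-m)k_j\qquad\text{for all }|l|\le|i|k_j.
\]
Telescoping from $0$ to $ik_j$ gives
\[
\|\theta_j(ik_j)-\pi^{ik_j}\theta_j(0)\|\le|i|k_j\,|\pi|^{(|i|+B+1-m)k_j}.
\]
Pass to the limit and apply \eqref{eq:approx} to the sequences $(ik_j)$ and $(0)$. This yields
\[
\log\|\theta(\varpi^iE)-\varpi^i\theta(E)\|\le|i|+B+1-m.
\]
As $m$ is arbitrary, the proposition follows.
\end{proof}

\begin{cor}\label{cor:local}
For all $\delta_1>0$ and $r\ge1$ there is $\varepsilon>0$ with the following property. Let $f\colon G(K)\to G'(K)$ be a $(1+\varepsilon,C)$-quasi-isometric embedding, let $k\ge(C+1)/\varepsilon$ be an integer, and let $g\in G(K)$. Then there is a decomposition of $V$ indexed by $\Omega$, with projectors $p_\chi$, such that
\[
\Big|\log\|x\|_{ga^{kv}}-\max_{\chi\in\Omega}\big(\log\|p_\chi x\|_g-k\chi(v)\big)\Big|\le\delta_1k
\]
for all $x\ne0$ and all $v\in Y$ with $|v|\le r$.
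\end{cor}

\begin{proof}
Otherwise there are counterexamples $(f_j,C_j,k_j,g_j)$ with $\varepsilon=1/j$. After translating in the source and in the target, we may assume that $g_j=1$ and $f_j(1)=1$. By Proposition~\ref{prop:integral}, the grading $V^1$ of the limit $f_\omega$ is indexed by $\Omega$.

Lift a basis adapted to $V^1$ to a sequence of bases over $K$. This defines decompositions of $V$ over $K$ for almost all $j$. For each of them the inequality fails at some pair $(v_j,x_j)$. We may assume that $v_j$ is constant and that $1\le\|x_j\|\le|\pi|$. In the limit this contradicts the formula of Lemma~\ref{lem:flat}.
\end{proof}

\section{From local to global gradings}\label{sec:global}
The decompositions of Corollary~\ref{cor:local} describe $f$ on balls in a flat. We now correct them to a single decomposition that describes $f$ on the whole flat.

\begin{prop}\label{prop:global}
For every $\delta>0$ there is $\varepsilon>0$ such that, for any $C$, every $(1+\varepsilon,C)$-quasi-isometric embedding $f\colon G(K)\to G'(K)$ is $(\Omega,\delta)$-graded.
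\end{prop}

\begin{proof}
Fix a basis of $Y$ and a constant $B_1$ such that every $v\in Y$ is a sum of at most $B_1|v|$ basis vectors and their negatives. Choose $e\in Y$ such that the numbers $\chi(e)$, $\chi\in\Omega$, differ pairwise by at least $1$. Choose an integer $m\ge4B_0|v|+2$ for all basis vectors $v$. Let $r$ be at least $m|e|$ and at least the length of every basis vector. Put $\delta_1=\min(1/10,\delta/(2B_1))$, and take $\varepsilon$ from Corollary~\ref{cor:local}.

Given $f$ and $C$, fix an integer $k\ge(C+1)/\varepsilon$ such that $\tau=|\pi|^k$ satisfies $\tau^{1/2}\ge2|\Omega|$. Let $g\in G(K)$, and for $w\in Y$ put
\[
\lambda_w(x)=k^{-1}\log\|x\|_{ga^{kw}}.
\]
For each $w$ the corollary provides summands $V_\chi(w)$ and projectors $p_\chi(w)$ with
\begin{equation}\label{eq:local}
\Big|\lambda_{w+v}(x)-\max_\chi\big(\lambda_w(p_\chi(w)x)-\chi(v)\big)\Big|\le\delta_1\qquad(|v|\le r).
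\end{equation}

\emph{Step 1: invariant cones along a line.}
Fix a line $w_i=w_0+ie$, $i\in\Z$, and put $s_x(i)=\lambda_{w_{i+1}}(x)-\lambda_{w_i}(x)$. Consider the following closed cones, each including $0$:
\[
\mathcal S_\chi(i)=\{x:s_x(i)\le-\chi(e)+2\delta_1\},\qquad
\mathcal T_\chi(i)=\{x:s_x(i)\ge-\chi(e)-2\delta_1\}.
\]
By \eqref{eq:local}, for integers $|t|\le2$ the function $t\mapsto\lambda_{w_{i+t}}(x)$ is within $\delta_1$ of a convex piecewise linear function whose slopes lie in $\{-\psi(e):\psi\in\Omega\}$.

If $x\in\mathcal S_\chi(i)$, this convex function has average slope at most $-\chi(e)+4\delta_1<-\chi(e)+1$ on $[0,1]$. Its slopes to the left of $0$ are then at most $-\chi(e)$. Hence $\mathcal S_\chi(i)\subset\mathcal S_\chi(i-1)$. The symmetric argument gives $\mathcal T_\chi(i-1)\subset\mathcal T_\chi(i)$.

Put
\[
A_\chi(i)=\bigoplus_{\psi(e)\ge\chi(e)}V_\psi(w_i),\qquad
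A'_\chi(i)=\bigoplus_{\psi(e)\le\chi(e)}V_\psi(w_i).
\]
By \eqref{eq:local} we have $A'_\chi(i)\subset\mathcal T_\chi(i)$, and $A_\chi(i)\subset\mathcal S_\chi(i')$ for $|i-i'|\le1$. If $\psi(e)<\chi(e)$, then $\mathcal S_\chi(i')\cap\mathcal T_\psi(i')=0$. So $A_\chi(i)$ meets a complement of $A_\chi(i')$ trivially. It follows that all the dimensions involved are independent of $i$.

Grassmannians over $K$ are compact. Take a limit point of $A_\chi(i)$ as $i\to+\infty$ and a limit point of $A'_\chi(i)$ as $i\to-\infty$, and let $V_\chi$ be their intersection. Then $\dim V_\chi\ge\dim V_\chi(w_0)$, and
\begin{equation}\label{eq:slope}
|s_x(i)+\chi(e)|\le2\delta_1\qquad(0\ne x\in V_\chi,\ i\in\Z).
\end{equation}

\emph{Step 2: comparison with the local decompositions.}
Let $w$ lie on the line and let $0\ne x\in V_\chi$. Apply \eqref{eq:local} with $v=\pm me$ and use \eqref{eq:slope}. For $\psi\ne\chi$ this gives
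\begin{equation}\label{eq:off}
\lambda_w(p_\psi(w)x)\le\lambda_w(x)-m+2\delta_1m+\delta_1\le\lambda_w(x)-m/2.
\end{equation}
Then \eqref{eq:local} with $v=0$ gives
\begin{equation}\label{eq:diag}
|\lambda_w(p_\chi(w)x)-\lambda_w(x)|\le\delta_1.
\end{equation}

Now let $x=\sum x_\psi$ with $x_\psi\in V_\psi$. Write $\nu$ for the norm $\|\cdot\|_{ga^{kw}}$, and choose $\chi$ so that $\nu(x_\chi)$ is maximal. By \eqref{eq:local}, \eqref{eq:off} and \eqref{eq:diag},
\[
\tau^{\delta_1}\nu(x)\ge\nu(p_\chi(w)x)\ge\big(\tau^{-\delta_1}-|\Omega|\tau^{-m/2}\big)\nu(x_\chi)\ge\tfrac12\tau^{-\delta_1}\nu(x_\chi).
\]
So the sum of the $V_\psi$ is direct. It equals $V$ by counting dimensions, and its projectors have $\nu$-norm at most $2\tau^{2\delta_1}$.

\emph{Step 3: the whole flat.}
By \eqref{eq:slope} and the bound on the projectors,
\[
V_\chi=\{x:\lambda_{w_i}(x)\le-\chi(e)i+2\delta_1|i|+O(1)\text{ for }i\in\Z\}.
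\]
Parallel lines stay at bounded distance, so $V_\chi$ does not depend on $w_0$. The conclusions of Step 2 therefore hold at every $w\in Y$.

Let $0\ne x\in V_\chi$, and let $v$ be a basis vector or its negative. By \eqref{eq:off}, \eqref{eq:diag} and the choice of $m$, the maximum in \eqref{eq:local} is attained at $\chi$. Thus
\[
|\lambda_{w+v}(x)-\lambda_w(x)+\chi(v)|\le2\delta_1.
\]
Summing these inequalities proves (G2) on $kY$, since $2B_1\delta_1\le\delta$. Condition (G1) on $kY$ was obtained in Step 2. Both extend to $Y$ because $f$ is coarsely Lipschitz. The resulting constant $M$ depends on $k$ and $C$, but not on $g$.
\end{proof}

\section{Superrigidity}\label{sec:proofs}
We first show that graded maps come from homomorphisms. No hypothesis on distortion is needed for this. The results of the introduction then follow.

\subsection{Graded maps are standard}

\begin{thm}\label{thm:graded}
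Let $f\colon G(K)\to G'(K)$ be $(\Omega,\delta)$-graded, with $(\Omega,\delta)$ admissible. There is a $K$-homomorphism $\rho\colon G\to G'$, depending only on $f$, whose weights on $V$ lie in $\Omega$ and which has the following property. For some map $h\colon G(K)\to Z(K)$ to the centralizer of $\rho(G)$,
\[
d'(f(g),\rho(g)h(g))=O(1),\qquad d'(h(g_1),h(g_2))\le B_0\delta\,d(g_1,g_2)+O(1).
\]
\end{thm}

\begin{proof}
Let $(V^g)$, $c$ and $\theta$ be given by Lemma~\ref{lem:system} and Proposition~\ref{prop:action}.

\emph{The homomorphism.}
By (G1), $c(u)$ is bounded when $u$ ranges over a compact subset of $U_\gamma(K)$. So $\theta$ is $\Q$-linear and locally bounded on each root space, and hence $K$-linear. By Lemma~\ref{lem:presentation} it extends to a homomorphism $\fg\to\fd\cong V$. As $G$ is simply connected, this is the differential of a $K$-homomorphism $\rho\colon G\to G'$. We have $\rho(\exp E)=c(\exp E)$ for all root vectors $E$. By (F1) and Proposition~\ref{prop:action}(b),
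\begin{equation}\label{eq:equiv}
\rho(g)V^{g'}_\chi=V^{gg'}_\chi\qquad(g,g'\in G(K)).
\end{equation}

We check that the $V_\chi$ are the weight spaces of $\rho(S)$. For $v\in Y$, let $D_v$ be the derivation acting on $V_\chi$ by the rational number $\chi(v)$. Lemma~\ref{lem:weights} applies because $\pi\in\Q$, and it gives $\theta(\fg_\gamma)\subset\fd_\gamma$. So $D_v-d\rho(v)$ commutes with $d\rho(\fg)$, and hence with $\rho(G)$. Conjugation by $\rho(\dot w)$ sends it to $D_{wv}-d\rho(wv)$, by \eqref{eq:equiv} and (S2). Thus the additive map $v\mapsto D_v-d\rho(v)$ is $W$-invariant, so it vanishes.

\emph{Bounded distance.}
For $g\in G(K)$ put $b(g)=\rho(g)^{-1}f(g)$. Fix $g'\in G(K)$. The points $gg'$ and $g$ are at constant distance. By (G1), the projector $p^{gg'}_\chi$ is bounded for $\|\cdot\|_g$, uniformly in $g$. By \eqref{eq:equiv}, this says that $b(g)^{-1}p^{g'}_\chi b(g)$ is bounded. For each root vector $E$, the operator $d\rho(E)$ is a polynomial in the projectors $p^{\exp E}_\chi$ and $p^1_\chi$. Root vectors generate $\fg$. So the homomorphisms $b(g)^{-1}\cdot d\rho$ stay in a compact subset of the space of Lie algebra homomorphisms $\fg\to V$.

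At every point of this space $H^1(\fg,V)=0$, by Whitehead's lemma. The implicit function theorem then shows, as in \cite{Weil}, that all orbit maps of $G'(K)$ are open. Hence the orbit of $d\rho$ is open and closed, and it is homeomorphic to $G'(K)/Z(K)$. It follows that $b(g)\in Z(K)D'$ for a fixed compact set $D'$. Choose $h(g)\in Z(K)$ with $b(g)\in h(g)D'$. This proves the first estimate.

\emph{The drift.}
Let $0\ne y\in V_\chi$, so that $\rho(g)y\in V^g_\chi$. The first estimate gives
\[
\log\|\rho(g)y\|_{ga^v}=\log\|h(ga^v)^{-1}y\|-\chi(v)+O(1).
\]
Comparing with (G2), we obtain
\[
\big|\log\|h(ga^v)^{-1}y\|-\log\|h(g)^{-1}y\|\big|\le\delta|v|+O(1).
\]
The elements of $Z(K)$ commute with the projectors $p^1_\chi$, so this inequality extends to all non-zero $y\in V$. By \eqref{eq:sup},
\[
d'(h(ga^v),h(g))\le B_0\delta|v|+O(1).
\]
The first estimate also shows that $d'(h(g),h(gb))$ is bounded for $b$ in a compact set, because $\rho(b)$ commutes with $Z(K)$. The Cartan decomposition (F1) now gives the second estimate.
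\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Choose $\delta>0$ such that $(\Omega,\delta)$ is admissible and $B_0\delta\le\eta$. Take $\varepsilon$ from Proposition~\ref{prop:global}. Theorem~\ref{thm:graded} then gives $\rho$ and $h$ satisfying (1) and (3).

We have $d'(1,\rho(a^v))=|v|_\rho+O(1)$ for a Euclidean seminorm $|\cdot|_\rho$ on $\fa$. This seminorm is determined by the multiplicities of the weights of $\rho$ in the simple ideals of $V$. The weights lie in $\Omega$, so $|\cdot|_\rho$ belongs to a finite list that depends only on $X$ and $X'$. Comparing $d'(f(1),f(a^v))$ with $d'(1,\rho(a^v))$ by means of Theorem~\ref{thm:graded}, we find
\[
\big||v|_\rho-|v|\big|\le(\varepsilon+B_0\delta)|v|\qquad(v\in\fa).
\]
If $\delta$ and $\varepsilon$ were chosen small enough, this forces $|\cdot|_\rho=|\cdot|$. The Cartan decomposition gives (2). In particular $\rho$ kills no almost simple factor of $G$, so its kernel is finite. \qed

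\subsection{Proof of Theorem~\ref{thm:morphisms}}
Let $\psi\colon X\to X'$ be an isometric embedding. Theorem~\ref{thm:main} applies to it for every $\eta>0$. By Theorem~\ref{thm:graded} the homomorphism $\rho$ does not depend on $\eta$, and then $h$ is unique up to a bounded error. For $g\in G(K)$ consider the convex function
\[
\varphi_g(x)=d'(\psi(gx),\rho(g)\psi(x))\qquad(x\in X).
\]
By (1) and (3), for every $\eta>0$ we have
\[
\varphi_g(g_1o)\le d'(h(gg_1)o',h(g_1)o')+O(1)\le2\eta\,d(o,g_1o)+O_{\eta,g}(1).
\]
So $\varphi_g$ grows sublinearly. Any two points of $X$ lie on a geodesic line, and therefore $\varphi_g$ is constant.

Let $u\in U_\gamma(K)$, and let $v\in Y$ vary so that $\gamma(v)\to\infty$. Then $u_v=a^{-v}ua^v$ tends to $1$. By (1), the points $y_v=h(a^v)^{-1}\rho(a^v)^{-1}\psi(a^vo)$ stay in a bounded set. Hence
\[
\varphi_u(a^vo)\le d(u_vo,o)+d'(\rho(u_v)y_v,y_v)\longrightarrow0.
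\]
Thus $\varphi_u=0$. The root groups generate $G(K)$, so $\psi$ is $\rho$-equivariant.

Finally, let $K=\Q_p$ and consider an injective morphism of affine $\R$-buildings in the sense of \cite{AFJ}. By definition, its underlying map $\psi$ is given in charts by one injective linear map between the model apartments, and this linear map intertwines the actions of the affine Weyl groups. The pull-back of the Euclidean metric of the target is therefore $W$-invariant. It defines an invariant metric on $X$. Any two points of $X$ lie in a common apartment, so $\psi$ is isometric for this metric, and the first part applies. \qed

\end{document}
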